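\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bA}{\mathbf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\OPT}{\text{\normalfont\scshape Opt}}

\title{Polynomial Hardness of Approximation for\\ Directed Steiner Forest and Set Cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that Directed Steiner Forest on $n$ vertices is NP-hard to approximate within $n^c$ for an absolute constant $c>0$, by a reduction that does not use the PCP theorem. We also prove that, under the Exponential Time Hypothesis, Set Cover with $m$ sets has no polynomial-time $m^{1/2-\epsilon}$-approximation, which is the optimal exponent.
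\end{abstract}

\section{Introduction}

An instance of Directed Steiner Forest consists of a directed graph on $n$ vertices with nonnegative arc costs, together with $k$ source--sink pairs. A solution is a set of arcs containing a path for every pair, and its cost is to be minimized. Set Cover is the special case in which arcs lead from one root to the sets and from the sets to their elements. In that case the optimal ratio is logarithmic in the number of elements \cite{Fei98,DS14}. For the general problem, ratios $O(k^{1/2+\epsilon})$ \cite{CEGS11} and $O(n^{2/3+\epsilon})$ \cite{BBMRY13} are known.

Whether a polynomial loss is necessary has been open since Dodis and Khanna \cite{DK99} ruled out ratio $2^{\log^{1-\epsilon}n}$, assuming that NP has no quasipolynomial-time algorithms. Dinur and Manurangsi \cite{DM18} ruled out ratio $k^{1/4-o(1)}$ under the Exponential Time Hypothesis (ETH), on instances with $k=n^{o(1)}$. A bound of $n^{\Omega(1)}$ follows from the Projection Games Conjecture \cite{Mos15}, but to our knowledge none was known under $\mathrm P\ne\mathrm{NP}$ or ETH. Lower bounds for the online version are studied in \cite{HLMT26}.

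Our starting point is the recent progress on online Set Cover. Korman's lower bound for that problem \cite{Kor04} rests on the PCP theorem. Levin \cite{Lev26}, following Doron-Arad and Naor \cite{DN26}, replaced the PCP by an explicit inner instance, copied many times in an outer structure. We show that explicit constructions of this shape also succeed offline, where they give a gap that reductions from Label Cover have not reached.

\begin{theorem}\label{thm:dsf}
Directed Steiner Forest is NP-hard to approximate within $n^{1/14080}$, even on acyclic graphs with costs in $\{0,1\}$. Unless $\mathrm{NP}=\mathrm{ZPP}$, it has no polynomial-time $n^{1/18-\epsilon}$-approximation for any $\epsilon>0$.
\end{theorem}

\begin{corollary}\label{cor:pres}
For some $c>0$, the following are NP-hard to approximate within $n^c$: Directed Steiner Forest with unit costs, and finding a subgraph with the fewest edges that preserves the distances of given pairs in an undirected unweighted graph.
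\end{corollary}

Our second theorem returns to Set Cover with $m$ sets, where \cite{DN26,Lev26} prove an online lower bound of $\Omega(\sqrt m)$. Offline, ratio $O(\sqrt m)$ is achievable in polynomial time, while Nelson's lower bound is $2^{\log^{1-o(1)}m}$ \cite{Nel07}. Bonnet, Lampis and Paschos \cite{BLP18} obtained $m^{\Omega(1)}$ from ETH together with the Projection Games Conjecture. We remove the conjecture and determine the exponent.

\begin{theorem}\label{thm:sc}
Assume ETH. For every $\epsilon>0$, unweighted Set Cover has no polynomial-time $m^{1/2-\epsilon}$-approximation.
\end{theorem}

Both theorems concern offline algorithms. The exponents in Theorem~\ref{thm:dsf} are far from the upper bounds, and our proof does not give polynomial hardness for Label Cover itself.

\section{Overview of the Construction}

We reduce from Exact Cover, written as the question of whether some subset of the polynomials $c_1,\dots,c_N\in\F_q[X]$ sums to a target $T$. The inner instance (Section~\ref{sec:inner}) is a family of \emph{tests}. A test fixes two points $\rho_1,\rho_2\in\F_q$. A path through the test chooses a subset and carries the values of its partial sum at these two points. After each choice the path crosses two paid arcs. Each of them displays one of the values and hides the other behind a random mask.

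An exact cover pays for one displayed value per point. Suppose that a solution pays for $\ell$ values per point on average. Then few polynomials agree with its purchases at a noticeable fraction of the points. A path whose partial sum leaves this short list has to be lucky at both $\rho_1$ and $\rho_2$, and this is unlikely enough for a union bound over all ways of leaving the list. So in most tests every path ends with a listed polynomial, and no listed polynomial other than $T$ matches $T$ at the two points. The argument tolerates $\ell$ close to $q^{1/3}$.

The tests cannot simply be overlaid, because a path could switch tests at a shared arc. The outer instance (Section~\ref{sec:outer}) therefore makes many copies of the paid arcs, indexed by points of a grid, and lays each test along a line. All directions lie on one sphere, so convexity forces every path to stay on its line. A solution might still tailor each copy to the tests that use it. We prevent this by assigning tests to lines at random, or by an explicit quartic map (Section~\ref{sec:proof}).

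Several ingredients are borrowed. Umans \cite{Uma99} obtained polynomial gaps without PCPs for monotone circuit problems, by encoding a witness so that a cheap solution contains few encodings. Following a short list of prefixes resembles the Goldreich--Levin decoder \cite{GL89}. The sphere is Behrend's \cite{Beh46}, and convex direction sets were used to force unique paths in \cite{Hes03,CE06}. The derandomization uses the Cauchy--Schwarz method of \cite{BNS92,Gow01}.

Theorem~\ref{thm:sc} also exploits short lists of polynomials, but has a separate proof (Section~\ref{sec:sc}) that does use a PCP. We write $\log$ for the binary logarithm, and set $\OPT=\infty$ for an infeasible instance. Infeasibility can be detected in polynomial time.

\section{The Inner Instance}\label{sec:inner}

Exact Cover asks whether some of the sets $S_1,\dots,S_N\subseteq[d]$ partition $[d]$, and is NP-hard \cite{Kar72}. By adding empty sets we may assume that $N\ge d$ and that $N$ is large. Fix an integer $\ell\ge1$ and a prime
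\begin{equation}\label{eq:q}
q>8192N^3\ell^3,
\end{equation}
and put $\F=\F_q$ and $w=2N$.

There are $w$ \emph{stations}. Each has one \emph{gate} for every triple in $\F^3$, where a gate is an arc of cost $1$ with its own two endpoints. A \emph{test} consists of a source, a sink, and arcs of cost $0$ called \emph{wires}. A wire leads from the source to a gate of station $1$, from a gate of station $j$ to a gate of station $j+1$, or from a gate of station $w$ to the sink.

A \emph{selection} $\bA=(A_1,\dots,A_w)$ lists a set $A_j\subseteq\F^3$ of gates for each station. It \emph{passes} a test if these gates and the wires of the test contain a source--sink path. A set of gates of one station is \emph{light} if its size is at most $\ell q^2$, and a selection is light if every $A_j$ is.

\begin{lemma}\label{lem:inner}
There is a family of $q^4$ tests, constructible in time polynomial in $q$, with the following properties.
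\begin{enumerate}
\item If an exact cover exists, some selection with $q^2$ gates per station passes every test.
\item Otherwise, every light selection passes at most a quarter of the tests.
\end{enumerate}
\end{lemma}

\subsection{The Construction}

Let $c_i=\sum_{e\in S_i}X^e$ and $T=\sum_{e=1}^dX^e$ in $\F[X]$. Since $q>N$, a set $I\subseteq[N]$ is an exact cover if and only if $\sum_{i\in I}c_i=T$. All polynomials in this section have degree at most $N$.

Tests are indexed by $\tau=(\rho_1,\rho_2,\mu_1,\mu_2)\in\F^4$. Write $f(\rho)=(f(\rho_1),f(\rho_2))$, and for $y=(y_1,y_2)\in\F^2$ put
\[
g_1(y)=(\rho_1,\,y_1,\,y_2+\mu_1),\qquad g_2(y)=(\rho_2,\,y_2,\,y_1+\mu_2).
\]
The test $\tau$ has the following wires, for all $y\in\F^2$ and $\sigma\in\{0,1\}$:
\begin{itemize}
\item from the source to gate $g_1(\sigma c_1(\rho))$ of station $1$;
\item from gate $g_1(y)$ of station $2i-1$ to gate $g_2(y)$ of station $2i$, for $i\le N$;
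\item from gate $g_2(y)$ of station $2i$ to gate $g_1(y+\sigma c_{i+1}(\rho))$ of station $2i+1$, for $i<N$;
\item from gate $g_2(T(\rho))$ of station $w$ to the sink.
\end{itemize}
The maps $g_1$ and $g_2$ are injective. Hence $\bA$ passes $\tau$ exactly when there is a set $I\subseteq[N]$ whose partial sums $f_i=\sum_{i'\in I,\,i'\le i}c_{i'}$ satisfy
\begin{equation}\label{eq:pass}
f_N(\rho)=T(\rho),\qquad g_e(f_i(\rho))\in A_{2i-2+e}\quad(i\in[N],\ e\in\{1,2\}).
\end{equation}

\subsection{The Analysis}

Given an exact cover with partial sums $f_i$, take $A_{2i-1}=A_{2i}=\{(x,f_i(x),z):x,z\in\F\}$. Then \eqref{eq:pass} holds for every test, which proves the first part of Lemma~\ref{lem:inner}.

For the second part, put $\eta=1/(64N\ell)$ and $M=2\ell/\eta=128N\ell^2$. For $A\subseteq\F^3$, let $G(A)$ be the set of polynomials $f$ with
\[
\Pr_{x,z\in\F}\big[(x,f(x),z)\in A\big]\ge\eta.
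\]

\begin{lemma}\label{lem:list}
If $A$ is light, then $|G(A)|<M$.
\end{lemma}
\begin{proof}
For $f\in G(A)$, the set $\{(x,f(x),z):x,z\in\F\}\cap A$ has at least $\eta q^2$ members. Two distinct polynomials agree at no more than $N$ points, so two such sets share at most $Nq$ members. If there were $M$ of them, inclusion--exclusion would give
\[
|A|\ge M\eta q^2-\tfrac12M^2Nq=2\ell q^2-8192N^3\ell^4q>\ell q^2,
\]
where the last step is \eqref{eq:q}.
\end{proof}

Fix a light selection. Let $G_i$ be the multiset union of $G(A_{2i-1})$ and $G(A_{2i})$, and let $G_0=\{0\}$. Thus $|G_i|\le2M$. For $i\in[N]$, define the multiset of \emph{candidates} $C_i=\{f+\sigma c_i:f\in G_{i-1},\ \sigma\in\{0,1\}\}$. We count the ways in which a path can cheat:
\begin{align*}
Z_i&=\sum_{f\in C_i}\ \prod_{e=1}^2\one\big[f\notin G(A_{2i-2+e})\big]\,\one\big[g_e(f(\rho))\in A_{2i-2+e}\big]\qquad(i\in[N]),\\
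Z_{N+1}&=\sum_{f\in G_N,\ f\ne T}\one\big[f(\rho)=T(\rho)\big].
\end{align*}
Put $Z(\bA,\tau)=Z_1+\dots+Z_{N+1}$.

\begin{lemma}\label{lem:Z}
Suppose there is no exact cover, and let $\bA$ be light. Then $Z(\bA,\tau)\ge1$ whenever $\bA$ passes $\tau$, and $\E_\tau Z(\bA,\tau)\le1/4$.
\end{lemma}
\begin{proof}
Let $f_1,\dots,f_N$ be as in \eqref{eq:pass}. If $f_i\notin G_i$ for some $i$, take the least such $i$. Then $f_i\in C_i$, and $f_i$ contributes $1$ to $Z_i$. Otherwise $f_N\in G_N$. Since there is no exact cover, $f_N\ne T$, and $f_N$ contributes $1$ to $Z_{N+1}$.

The multisets $G_i$ and $C_i$ do not depend on $\tau$. For a fixed $f$ and uniform $\tau$, the quadruple
\[
(\rho_1,\ f(\rho_2)+\mu_1,\ \rho_2,\ f(\rho_1)+\mu_2)
\]
is uniform on $\F^4$. So $g_1(f(\rho))$ and $g_2(f(\rho))$ are independent, and each is distributed as $(x,f(x),z)$ for uniform $x,z$. Every term of $Z_i$ therefore has expectation at most $\eta^2$, and
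\[
\E Z_i\le4M\eta^2=\frac1{8N}\qquad(i\in[N]).
\]
Finally, $\E Z_{N+1}\le2M(N/q)^2\le1/8$ by \eqref{eq:q}.
\end{proof}

Markov's inequality now completes the proof of Lemma~\ref{lem:inner}. The derandomization needs one more property of $Z$. Call a function of a light selection \emph{simple} if it has the form $h_1(A_{j_1})h_2(A_{j_2})h_3(A_{j_3})$, where each $h_r$ takes values in $[-1,1]$.

\begin{lemma}\label{lem:simple}
For each $\tau$, the function $Z(\cdot,\tau)$ is a linear combination of simple functions whose coefficients have absolute values summing to at most $q^5$.
\end{lemma}
\begin{proof}
Order all polynomials in a fixed way. For $2\le i\le N$, index the terms of $Z_i$ by $j\in\{2i-3,2i-2\}$, $r\in[M]$ and $\sigma\in\{0,1\}$. The corresponding candidate $f$ is the $r$-th member of $G(A_j)$ plus $\sigma c_i$, and the term is zero if there is no $r$-th member. Thus $f$ depends only on $A_j$. For $i=1$ the two candidates are constant. The term equals
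\[
\sum_{y\in\F^2}\one\big[f\text{ exists and }f(\rho)=y\big]\prod_{e=1}^2\one\big[g_e(y)\in A_{2i-2+e}\big]\,\one\big[f\notin G(A_{2i-2+e})\big].
\]
Let $\theta$ assign independent uniform signs to the polynomials. Then
\[
\one[f\notin G(A)]=1-M\,\E_\theta\Big[\theta(f)\cdot\frac1M\sum_{f'\in G(A)}\theta(f')\Big].
\]
For fixed $\theta$, the bracket is a function of $f$ times a function of $A$, both bounded by $1$ in absolute value. Substitute this identity for $e=1,2$, with independent copies of $\theta$, and expand. The term becomes a combination of simple functions of $A_j,A_{2i-1},A_{2i}$ with total coefficient at most $q^2(1+M)^2$.

There are at most $4NM$ terms in $Z_1,\dots,Z_N$. Also, $Z_{N+1}$ is a sum of two functions of one station each, both bounded by $M$. By \eqref{eq:q}, the total is at most $4NMq^2(1+M)^2+2M\le q^5$.
\end{proof}

\section{Laying the Tests Along Lines}\label{sec:outer}

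Fix integers $D\ge3$, $K\ge1$ and $Q\ge wK$. Vectors in $\{0,\dots,K-1\}^D$ have at most $DK^2$ different Euclidean norms. Let $\cB$ be a largest set of these vectors with a common norm, so that
\begin{equation}\label{eq:B}
|\cB|\ge K^{D-2}/D.
\end{equation}
A \emph{line} is a pair $\lambda=(a,b)$ in $\cL=\Z_Q^D\times\cB$. Its $j$-th position is $a+jb\in\Z_Q^D$.

A \emph{light family} consists of a light set $A_{j,x}\subseteq\F^3$ for every $j\in[w]$ and $x\in\Z_Q^D$. Each line reads from it the light selection $\bA(\lambda)=(A_{j,a+jb})_{j\in[w]}$.

\begin{lemma}\label{lem:outer}
Assign a test $\tau_\lambda$ to every line $\lambda$. One can construct an acyclic Directed Steiner Forest instance with costs in $\{0,1\}$ and $n=2wQ^Dq^3+2|\cL|$ vertices, in time polynomial in $n$, such that the following hold.
\begin{enumerate}
\item If an exact cover exists, then $\OPT\le wQ^Dq^2$.
\item If $\OPT\le\ell Q^Dq^2/4$, then there is a light family for which $\bA(\lambda)$ passes $\tau_\lambda$ on at least three quarters of the lines.
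\end{enumerate}
\end{lemma}

\subsection{The Construction}

For each $j\in[w]$ and $x\in\Z_Q^D$, create a copy $(j,x)$ of station $j$. For each line $\lambda=(a,b)$, create a source $s_\lambda$ and a sink $t_\lambda$, and add the wires of $\tau_\lambda$, using the copy $(j,a+jb)$ in place of station $j$. The pairs to be connected are $(s_\lambda,t_\lambda)$ for $\lambda\in\cL$. The cost of a solution is the number of gates in it.

\subsection{The Analysis}

\paragraph{A cheap solution from an exact cover.}
Take the selection from the first part of Lemma~\ref{lem:inner}. Buy its $j$-th set of gates in every copy of station $j$, and buy all wires. This connects every pair at cost $wQ^Dq^2$.

\paragraph{Paths stay on their lines.}
Consider any path from $s_\lambda$ to $t_\lambda$, where $\lambda=(a,b)$. It visits copies $(1,x_1),\dots,(w,x_w)$ with $x_1=a+b$ and $x_w=a+wb$. The wire it takes from $(j,x_j)$ to $(j+1,x_{j+1})$ belongs to a line with some direction $b_j\in\cB$, so $x_{j+1}=x_j+b_j$. Therefore
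\[
\sum_{j=1}^{w-1}b_j\equiv(w-1)b\pmod Q.
\]
The coordinates of both sides lie in $[0,Q)$, so equality holds over the integers. All directions have the same norm, and thus
\[
\sum_{j=1}^{w-1}\|b_j-b\|^2=2(w-1)\|b\|^2-2\Big\langle\sum_{j=1}^{w-1}b_j,\ b\Big\rangle=0.
\]
It follows that $b_j=b$ and $x_j=a+jb$ for all $j$. A line is determined by its direction and its $j$-th position, so the path uses only wires of $\lambda$.

\paragraph{A light family from a cheap solution.}
Take a solution of cost at most $\ell Q^Dq^2/4$. Call a copy \emph{heavy} if more than $\ell q^2$ of its gates are bought. There are at most $Q^D/4$ heavy copies. Each copy lies on a $Q^{-D}$ fraction of the lines, so at least three quarters of the lines meet no heavy copy.

Let $A_{j,x}$ be empty if $(j,x)$ is heavy, and otherwise let it be the set of gates bought there. If $\lambda$ meets no heavy copy, the solution's path from $s_\lambda$ to $t_\lambda$ shows that $\bA(\lambda)$ passes $\tau_\lambda$. This proves Lemma~\ref{lem:outer}.

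\section{Proof of Theorem~\ref{thm:dsf}}\label{sec:proof}

The two thresholds in Lemma~\ref{lem:outer} differ by the factor $\ell/(8N)$. To obtain this gap it suffices to assign tests so that, when there is no exact cover,
\begin{equation}\label{eq:goal}
\text{every light family passes $\tau_\lambda$ on fewer than three quarters of the lines.}
\end{equation}

\emph{Random tests.}
Let $D$ and $C$ be constants and $\ell=N^C$. Choose a prime $q\le2^{14}N^3\ell^3$ satisfying \eqref{eq:q}. Let $K$ be the least integer with $K^{D-2}\ge2Dwq^3$, and put $Q=wK$. By \eqref{eq:B}, the number of gates is $wQ^Dq^3\le|\cL|/2$, so there are at most $2^{|\cL|/2}$ light families.

Choose the tests $\tau_\lambda$ independently and uniformly, and suppose there is no exact cover. A fixed light family passes on each line with probability at most $1/4$, by Lemma~\ref{lem:inner}. By Hoeffding's inequality it passes on three quarters of the lines with probability at most $e^{-|\cL|/2}$. Hence \eqref{eq:goal} fails with probability at most $(2/e)^{|\cL|/2}=o(1)$.

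The number of vertices satisfies
\[
n\le3|\cL|\le3w^DK^{2D}=O\big(N^D(N^{10}\ell^9)^{2D/(D-2)}\big).
\]
Taking $D$ large and then $C$ large gives $\ell/(8N)\ge n^{1/18-\epsilon}$ for large $N$. The first part of Lemma~\ref{lem:outer} holds for every assignment of tests, so the error is one-sided. An $n^{1/18-\epsilon}$-approximation would thus put Exact Cover in coRP, which implies $\mathrm{NP}=\mathrm{ZPP}$.

\medskip
\emph{Explicit tests.}
Choose a prime $q$ with $(12N)^{128}\le q\le2(12N)^{128}$, and set
\[
\ell=\lfloor q^{1/4}\rfloor,\qquad D=1408,\qquad Q=q,\qquad K=\lfloor q/w\rfloor.
\]
Then \eqref{eq:q} holds, and positions lie in $\F^D$. Split the $D$ coordinates into four equal groups. Define $\psi:\F^D\to\F^4$ by letting $\psi(a)_r$ be the sum of $a_\nu^4$ over the coordinates $\nu$ in group $r$. Assign the test $\psi(a)$ to the line $(a,b)$.

\begin{lemma}\label{lem:mix}
For all $\tau\in\F^4$, $j_1,j_2,j_3\in[w]$ and $h_1,h_2,h_3:\F^D\to[-1,1]$,
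\[
\Big|\E_{(a,b)\in\cL}\Big[\big(\one[\psi(a)=\tau]-q^{-4}\big)\prod_{r=1}^3h_r(a+j_rb)\Big]\Big|\le\tfrac14q^{-9}.
\]
\end{lemma}
\begin{proof}
Let $\chi(x)=\exp(2\pi\mathrm ix/q)$. We have
\[
\one[\psi(a)=\tau]-q^{-4}=q^{-4}\sum_{\xi\in\F^4\setminus\{0\}}\chi\big(\xi\cdot(\psi(a)-\tau)\big).
\]
It therefore suffices to prove the bound with this factor replaced by $\chi(P(a))$, where $P(a)=\sum_\nu\alpha_\nu a_\nu^4$ has at least $D/4$ nonzero coefficients. The resulting expectation is $Y/\beta$, where $\beta=|\cB|/q^D$ and
\[
Y=\E_{a,b\in\F^D}\Big[\chi(P(a))\,\one[b\in\cB]\prod_{r=1}^3h_r(a+j_rb)\Big].
\]

For independent uniform $u_1,\dots,u_4\in\F^D$, the pair
\[
a=u_1+u_2+u_3+u_4,\qquad b=-(u_1/j_1+u_2/j_2+u_3/j_3)
\]
is uniform on $\F^D\times\F^D$. The factor $h_r(a+j_rb)$ does not depend on $u_r$, and $\one[b\in\cB]$ does not depend on $u_4$. Apply Cauchy--Schwarz four times. The $r$-th application duplicates $u_r$ and discards the copies of the bounded factor that does not depend on it. What remains is the character of a fourth finite difference of $P$:
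\[
|Y|^{16}\le\E_{v_1,\dots,v_4\in\F^D}\chi\Big(24\sum_\nu\alpha_\nu v_{1\nu}v_{2\nu}v_{3\nu}v_{4\nu}\Big)\le(3/q)^{D/4}.
\]
For the last step, each coordinate with $\alpha_\nu\ne0$ contributes the factor $\Pr[v_{1\nu}v_{2\nu}v_{3\nu}=0]\le3/q$.

By \eqref{eq:B} and $q/(4N)\le K\le q$, we have $1/\beta\le Dq^2(4N)^D$. Since $(12N)^D\le q^{D/128}=q^{11}$,
\[
|Y|/\beta\le Dq^2\cdot3^{-D}q^{11}\cdot(3/q)^{22}=D\,3^{22-D}q^{-9}\le\tfrac14q^{-9}.\qedhere
\]
\end{proof}

Suppose there is no exact cover, and fix a light family. A simple function of $\bA(\lambda)$ is a product of the kind treated in Lemma~\ref{lem:mix}. Lemmas~\ref{lem:Z}, \ref{lem:simple} and~\ref{lem:mix} give
\begin{align*}
\Pr_\lambda\big[\bA(\lambda)\text{ passes }\psi(a)\big]
&\le\sum_{\tau\in\F^4}\E_\lambda\big[\one[\psi(a)=\tau]\,Z(\bA(\lambda),\tau)\big]\\
&\le\E_\lambda\E_\tau Z(\bA(\lambda),\tau)+q^4\cdot q^5\cdot\tfrac14q^{-9}\le\tfrac12.
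\end{align*}
So \eqref{eq:goal} holds. The reduction is deterministic and takes polynomial time. Moreover $n\le q^{2D}$, and the gap is
\[
\frac{\ell}{8N}\ge\frac{q^{1/4}}{16N}\ge q^{1/5}\ge n^{1/14080}.
\]
This completes the proof of Theorem~\ref{thm:dsf}.

\begin{proof}[Proof of Corollary~\ref{cor:pres}]
We may assume the instance is feasible. Replace each gate by a path of $n^2$ arcs, and give every arc cost $1$. There are fewer than $n^2$ wires, so the new optimum lies between $n^2\OPT$ and $2n^2\OPT$. The new graph has at most $n^3$ vertices, so the gap remains polynomial. Its vertices form layers, with all sources in the first layer, all sinks in the last, and each arc advancing by one layer. If directions are ignored, the shortest paths between a source and its sink are therefore exactly the directed paths.
\end{proof}

\section{Proof of Theorem~\ref{thm:sc}}\label{sec:sc}

The notation of this section is independent of the preceding ones. We use two published results. First, ETH implies that 3SAT with $s$ clauses cannot be solved in time $2^{o(s)}$ \cite{IPZ01}. Second, Dinur's quasilinear PCP \cite{Din07}, followed by degree reduction \cite{PY91}, maps such a formula in polynomial time to a 3-CNF $\varphi$ with $N\le s\log^{O(1)}s$ variables, each occurring in at least one and at most $B$ clauses. If the original formula is satisfiable, so is $\varphi$. Otherwise every assignment violates a $\gamma$ fraction of the clauses of $\varphi$. Here $B$ and $\gamma>0$ are constants, and we may assume $N$ is large.

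As in Levin's inner instance, we create an element to defeat every inadequate local solution. The tests that keep these solutions local are adapted from list decoding of tensor codes \cite{GGR11,HRW17}.

\subsection{The Construction}

Fix an integer $h\ge4$ with $3/(2h)<\epsilon$. Let $b=\lceil N^{1/h}\rceil$, choose a prime $p\in[2b,4b]$, and put
\[
W=\lceil b\log p\rceil,\qquad R=\lceil N/b^2\rceil,\qquad t=\lceil4\log N\rceil.
\]
We let $\tilde O$ hide powers of $\log N$. A \emph{value} is a univariate polynomial over $\F_p$ of degree less than $b$.

\begin{lemma}\label{lem:code}
In time $2^{O(WR)}$ one can assign to each value a \emph{word}, meaning a subset of $[W]\times[R]$ with one member in each of the $W$ rows, so that every $X\subseteq[W]\times[R]$ with $|X|\le WR/2$ contains the words of at most $WR+2$ values.
\end{lemma}
\begin{proof}
By the AM--GM inequality, a uniform word lies in such an $X$ with probability at most $2^{-W}$. Choose the words one at a time to minimize $\sum_X2^{\kappa(X)}$, where the sum is over these $X$ and $\kappa(X)$ counts the words chosen so far that lie in $X$. By averaging, each choice multiplies the sum by at most $1+2^{-W}$. There are $p^b\le2^W$ values, so the final sum is at most $e2^{WR}$.
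\end{proof}

Identify the variables of $\varphi$ with distinct points of $[b]^h\subseteq\F_p^h$. A \emph{block of level $j$} is an axis-parallel line
\[
(u_1,\dots,u_{j-1},*,v_{j+1},\dots,v_h),\qquad u_i\in\F_p,\quad v_i\in[b].
\]
There are $\Lambda=\Theta(N/b)$ blocks. A value given to a block is read as a function of its free coordinate. Each block has its own $WR$ sets, indexed by $[W]\times[R]$. Thus $m=\Lambda WR\le N^2$.

A \emph{check} consists of sequences $U_1,\dots,U_{h-1}\in\F_p^t$ and a sequence of $t^{h+1}$ clauses. For each variable $v$ in these clauses and each level $j$, it \emph{reads} the blocks $(u,*,v_{j+1},\dots,v_h)$ with $u\in U_1\times\dots\times U_{j-1}$. This makes $\tilde O(1)$ reads. A choice of values for the blocks read is \emph{accepted} if intersecting blocks agree at their common point, and the level-$1$ blocks give these variables Boolean values that satisfy the chosen clauses.

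For each check, let $\mathcal S$ be the family of all sets belonging to the blocks it reads. For every $X\subseteq\mathcal S$ such that no accepted choice has all its words inside $X$, create an element that belongs exactly to the sets in $\mathcal S\setminus X$. There are $2^{\tilde O(1)}$ checks, so the whole construction takes time $2^{\tilde O(WR)}=2^{\tilde O(N/b)}=2^{o(s)}$.

\subsection{The Analysis}

Suppose $\varphi$ is satisfiable. Extend a satisfying assignment to a polynomial on $\F_p^h$ of degree less than $b$ in each coordinate. In each block, buy the word of the restriction of this polynomial. These values are accepted by every check, so each $X$ above misses a bought set of $\mathcal S$. Hence $\OPT\le\Lambda W$.

Now suppose $\varphi$ is unsatisfiable. Let $A$ be a family of at most $m/\log^CN$ sets, where $C$ is a large constant. Call a block \emph{heavy} if $A$ contains more than half of its sets. There are at most $2\Lambda/\log^CN$ heavy blocks. For every other block, \emph{list} the values whose words lie in $A$. By Lemma~\ref{lem:code}, each list has at most $WR+2\le N$ members. Choose a uniformly random check. We bound three events.

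\emph{A heavy block is read.} A given position in a random clause holds a given variable with probability at most $3B/N$. At most $b^j$ variables share their last $h-j$ coordinates. So a given read at level $j$ hits a given block with probability at most $p^{-(j-1)}\cdot3Bb^j/N=O(1/\Lambda)$. For large $C$, this event has probability at most $1/4$.

\emph{For some $j<h$, two listed values of a level-$j$ block agree on all of $U_j$.} Distinct values agree at a random point with probability at most $1/2$. This event therefore has probability at most $\Lambda N^22^{-t}\le1/4$.

\emph{The second event does not occur, but some choice of listed values is accepted.} Fix $U_1,\dots,U_{h-1}$ for which the second event does not occur. The level-$h$ blocks that are read do not depend on the clauses. There are at most $N^{t^{h-1}}$ choices of listed values for them; fix one.

For each variable $v$, there is at most one way to extend this choice to listed values on the blocks read for $v$ so that intersecting blocks agree. Indeed, the values at level $j+1$ determine the value of each such level-$j$ block at all points of $U_j$, and hence determine it within its list. Give $v$ the resulting value at level $1$, or $0$ if there is no extension or the result is not Boolean.

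This assignment is independent of the random clauses, and any accepted listed choice extending the fixed one agrees with it. It satisfies all $t^{h+1}$ clauses with probability at most $e^{-\gamma t^{h+1}}$. The third event thus has probability at most $N^{t^{h-1}}e^{-\gamma t^{h+1}}\le1/4$.

Some check avoids all three events. For that check, no accepted choice has all its words in $X=A\cap\mathcal S$, so $A$ fails to cover the element created for $X$. Consequently $\OPT>m/\log^CN$. The gap between the two cases is at least
\[
\frac{R}{\log^CN}\ge N^{1-3/h}\ge m^{1/2-\epsilon}.
\]
A polynomial-time $m^{1/2-\epsilon}$-approximation would decide the original formula in time $2^{o(s)}$, contradicting ETH.

\section{AI Disclosure}

The proofs and the text were produced by an AI model, Claude, starting from \cite{Lev26}. They have not been checked by a human referee or a proof assistant.

\end{document}
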